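# Order ideals and a nonlinear Krull height theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be an element of a finitely generated module $N$ over a Noetherian ring $R$. For $R$ locally equidimensional and universally catenary, Eisenbud, Huneke and Ulrich gave a valuative condition under which the order ideal $N^*(x)$ has height at most the rank of $N$. We replace this sufficient condition by an exact formula. The height is the least transcendence degree of an algebra of polynomials in which $x$ becomes nilpotent modulo the maximal ideal of a local domain. With asymptotic grade in place of height, the formula holds over every Noetherian ring.

We deduce bounds for determinantal ideals. A companion connectedness theorem proves the conjecture of Fulton and Lazarsfeld on symmetric degeneracy loci.

## Introduction

Let $N$ be a finitely generated module over a Noetherian ring $R$, and write $N^*=\operatorname{Hom}_R(N,R)$. The *order ideal* of $x\in N$ is $N^*(x)=\{\xi(x)\mid \xi\in N^*\}$.

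When $N$ is free, Krull's theorem bounds the height of a proper order ideal by the rank of $N$. For any module over a local ring $(R,\mathfrak m)$, Eisenbud and Evans [1976] and Bruns [1981] obtained the same bound for $x\in\mathfrak mN$. The bound can fail for minimal generators, and Eisenbud, Huneke and Ulrich [2002] asked when it holds.

Their answer is the Generalized Height Theorem [2002, 3.1]. For a homomorphism from $R$ to a local domain $(S,\mathfrak n)$, let $SN$ denote $S\otimes_RN$ modulo $S$-torsion. For a prime $Q$, let $\operatorname{rf}_Q(N)$ be the largest rank of a free summand of $N_Q$. The theorem says that if $R$ is locally equidimensional and universally catenary and $x\in\mathfrak nSN$, then $\operatorname{ht}N^*(x)\le \operatorname{rf}_Q(N)$ for every minimal prime $Q$ that maps to zero in $S$. We take up the question that remains:

> *Is there a condition of this kind that is necessary as well as sufficient, and what happens over an arbitrary Noetherian ring?*

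A small example shows what the linear condition misses. Let $R=\Bbbk[u^2,uv,v^2]$, with irrelevant ideal $\mathfrak m$, and set
$$M=Ru+Rv,\qquad N=Me_1\oplus Me_2,\qquad x=ue_1+ve_2 .$$
Then $N^*(x)=\mathfrak m$ has height $2=\operatorname{rank}N$. But $x\in\mathfrak nSN$ never holds. By Lemma 1.2 it suffices to test valuation rings $V\supset R$, and one of $u,v$ generates $VM$. On the other hand, $(\operatorname{Sym}^2N)^{**}$ is free on $e_1^2,e_1e_2,e_2^2$, and
$$x^2=u^2e_1^2+2uv\,e_1e_2+v^2e_2^2\in\mathfrak m(\operatorname{Sym}^2N)^{**}.$$

The strongest later results we know are those of Flenner and Ulrich [2005]. They extend the height bound, including its valuative form, to degeneracy loci and other cones, and they prove connectedness statements. In characteristic $p$ they weaken the hypothesis $x\in\mathfrak mN$ to a Frobenius condition called $p$-ampleness. They also define *ampleness*, which for one element means that $x^k\in\mathfrak m(\operatorname{Sym}^kN)^{**}$ for large $k$. This weaker condition is the local counterpart of the hypothesis in Fulton and Lazarsfeld [1981], but their theorems do not cover it.

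We allow arbitrary polynomials. If $\xi_1,\dots,\xi_m$ generate $N^*$, then $N^*(x)$ is generated by the coefficients of the linear form $\sum\xi_i(x)T_i$. The following special case of Theorem 3.1 therefore computes the height of any order ideal.

**Theorem.** *Let $R$ be a universally catenary Noetherian domain, let $x=x_1T_1+\dots+x_mT_m$, and suppose that $I=(x_1,\dots,x_m)$ is proper. Then $\operatorname{ht}I$ is the least transcendence degree over $R$ of a subalgebra $A\subset R[T_1,\dots,T_m]$ with the following property: $x\in A$, and for some local domain $(S,\mathfrak n)\supset R$, a power of $x$ lies in $\mathfrak nS[A]$.*

The Generalized Height Theorem is the upper bound obtained from algebras generated by linear forms. Such algebras do not always attain the minimum (Example 3.4).

Section 1 recalls asymptotic grade, which replaces height over a general ring. Section 2 contains the main step, a lifting theorem for valuations. In Section 3 we prove the formula and deduce the following.

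**Theorem.** *Let $R$ be any Noetherian ring and $R\to(S,\mathfrak n)$ a homomorphism to a local domain. If $x^k\in\mathfrak nS(\operatorname{Sym}^kN)^{**}$ for some $k\ge1$, then $N^*(x)$ has asymptotic grade at most $\operatorname{rf}_Q(N)$ for every minimal prime $Q$ that maps to zero in $S$.*

We also show that height can be used here exactly when $R$ is locally equidimensional and universally catenary (Proposition 3.3). Section 4 treats determinantal ideals and extends the nonemptiness theorem of Fulton and Lazarsfeld from ample to big vector bundles. Section 5 proves connectedness under the ampleness hypothesis of Flenner and Ulrich.

Our upper bounds rest on Gabber's theorems on the étale cohomology of excellent schemes, and we do not know an elementary proof. The idea of replacing the nonvanishing locus of a section by an affine bundle and applying a Lefschetz theorem comes from Sommese [1978] and Fulton and Lazarsfeld [1981].

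## 1. Asymptotic Grade and Valuations

Throughout, $R$ is Noetherian, but the local domains $(S,\mathfrak n)$ need not be. The unit ideal has infinite height, and "DVR" means a rank one discrete valuation ring.

Given $R\to S$, let $L$ be the fraction field of $S$. For any $R$-module $M$ we identify $SM$ with the $S$-submodule of $L\otimes_RM$ generated by $M$. For a subalgebra $A$ of $R[T]=R[T_1,\dots,T_m]$, we write $S[A]$ for the $S$-subalgebra of $S[T]$ generated by the image of $A$. There is a surjection $SA\to S[A]$. It is bijective if $R\subset S$, because $L$ is then flat over $R$.

**Definition 1.1.** The *asymptotic grade* of an ideal $I$ is
$$\operatorname{agr}I=\min\ \operatorname{ht}\big(I\cdot\widehat{R_{\mathfrak p}}/z\big),$$
where $\mathfrak p$ runs over the primes containing $I$ and $z$ over the minimal primes of $\widehat{R_{\mathfrak p}}$.

This invariant is due to Rees; see McAdam [1983, Chapter V]. We use only the displayed formula. It gives $\operatorname{grade}I\le\operatorname{agr}I\le\operatorname{ht}I$, and $\operatorname{agr}I=\operatorname{ht}I$ if every $\widehat{R_{\mathfrak p}}$ is equidimensional. By a theorem of Ratliff, the last condition holds if and only if $R$ is locally equidimensional and universally catenary (Matsumura [1986, 31.6 and 31.7]).

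The first lemma lets us shrink the kernel of $R\to S$.

**Lemma 1.2.** *Let $M$ be an $R$-module and $u\in M$, and suppose that $u\in\mathfrak nSM$. Let $Q$ be a prime of $R$ that maps to zero in $S$. Then there is a homomorphism with kernel $Q$ from $R$ to a DVR $(V,\mathfrak n_V)$ such that $u\in\mathfrak n_VVM$, and such that $\mathfrak n_V$ and $\mathfrak n$ have the same preimage in $R$.*

*Proof.* Map a polynomial ring over $R/Q$, possibly in infinitely many variables, onto $L$. Let $(O,\mathfrak o)$ be its localization at the kernel, so that $O/\mathfrak o=L$. The preimage $S'\subset O$ of $S$ is a local domain containing $R/Q$. Its maximal ideal $\mathfrak n'$ is the preimage of $\mathfrak n$ and contains $\mathfrak o$.

Write $1\otimes u=\sum n_i\otimes m_i$ in $L\otimes M$ with $n_i\in\mathfrak n$, and lift the $n_i$ to $\mathfrak n'$. The resulting equation holds in $O\otimes M$ up to tensors with first factor in $\mathfrak o$. Hence $1\otimes u=\sum s_j\otimes m_j'$ in $O\otimes M$, with finitely many $s_j\in\mathfrak n'$.

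Let $S''$ be the localization of $(R/Q)[s_1,s_2,\dots]$ at the contraction of $\mathfrak n'$. The equation holds over the fraction field of $O$, hence over its subfield $\operatorname{Frac}S''$. Since $S''$ is a Noetherian local domain, it is dominated by a DVR $V$, and $V$ has the required properties. ∎

The second lemma supplies all of our sharpness statements. Its proof is close in spirit to the characterization of quasi-unmixed rings in Ratliff [1974].

**Lemma 1.3.** *Let $\mathfrak p\supset I$ be a prime, let $z$ be a minimal prime of $\widehat{R_{\mathfrak p}}$, and set $h=\operatorname{ht}(I\cdot\widehat{R_{\mathfrak p}}/z)$. There exist $y_1,\dots,y_h\in I$, an element $g\in R$, an integer $k\geq1$, and a homomorphism from $R$ to a DVR $(V,\mathfrak n_V)$ whose kernel is a minimal prime $Q$, such that*
$$gI^k\subset(y_1,\dots,y_h),\qquad g\notin Q,\qquad y_i/g\in\mathfrak n_V\ \text{ for all } i.$$

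*Proof.* Localize $\widehat{R_{\mathfrak p}}$ at a prime containing $I$ and $z$ whose height modulo $z$ is $h$. We obtain a flat $R$-algebra $R'$ such that $R'/z$ has dimension $h$ and $I(R'/z)$ is primary to the maximal ideal. By prime avoidance we can choose $y_1,\dots,y_h\in I$ forming a system of parameters of $R'/z$. Let $V$ be a DVR dominating $R'/z$, with valuation $v$. The kernel of $R\to V$ is a minimal prime by going down.

Since $z$ is minimal, there is $b\in R'\setminus z$ with $bz^e=0$ for some $e$. Replace the $y_i$ by powers so that $v(y_i)>v(b)$, and put $J=(y_1,\dots,y_h)$. For large $k$ we have $I^kR'\subset JR'+z^e$. Therefore, by flatness,
$$b\in JR':I^kR'=(J:I^k)R'.$$
So some $g\in J:I^k$ satisfies $v(g)\le v(b)$. ∎

## 2. Lifting Valuations

We first state the results from étale cohomology that we need. Let $R$ be an excellent local domain and $X=\operatorname{Spec}R$. Let $\ell$ be a prime number invertible in $R$, and put $\Lambda=\mathbb Z/\ell$. Schemes will be separated and of finite type over $X$, and sheaves will be étale sheaves of $\Lambda$-modules.

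Fix an integer $a$. For a point $y$ lying over $\mathfrak p\in X$, set
$$\delta(y)=a-\operatorname{ht}\mathfrak p+\operatorname{trdeg}_{k(\mathfrak p)}k(y).$$
For a scheme or a sheaf, $\delta$ denotes the supremum over its points or its support. The following theorems of Gabber are proved in Illusie, Laszlo and Orgogozo [2014].

- **Finiteness** (XIII, 1.1.1). The functors $Rf_*$ preserve the categories $D^b_c$ of bounded constructible complexes.
- **Affine Lefschetz** (XV, 1.1.2). If $f$ is affine and $\mathcal G$ is a constructible sheaf, then $\delta(R^qf_*\mathcal G)\le\delta(\mathcal G)-q$.
- **Duality** (XVII, 0.2). There are complexes $\omega_Y\in D_c^b(Y)$, compatible with the functors $f^!$, such that $\mathbb D=R\mathcal Hom(-,\omega_Y)$ preserves $D^b_c(Y)$ and $\mathbb D\mathbb D\cong\mathrm{id}$. If $Y$ is regular and irreducible with $\delta(Y)=e$, then $\omega_Y\cong\Lambda(e)[2e]$.

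Biduality and Verdier's formula $\mathbb DRf_!=Rf_*\mathbb D$ give
$$\mathbb DRf_*=Rf_!\mathbb D.\tag{1}$$
We also have
$$\mathcal H^q(\omega_Y)=0\quad\text{for } q<-2\delta(Y).\tag{2}$$
To see this, assume $Y$ is reduced and choose a regular irreducible open subset $j:Y^0\to Y$ with complement $i:Y'\to Y$. Then apply Noetherian induction to the triangle $i_*\omega_{Y'}\to\omega_Y\to Rj_*\omega_{Y^0}$.

From Artin, Grothendieck and Verdier [1973] we use three further facts. The functor $Rf_!$ commutes with arbitrary base change (XVII, 5.2.6). If $\pi$ is a Zariski locally trivial bundle of affine spaces, then $\mathcal G\cong R\pi_*\pi^*\mathcal G$ (XV, 2.2). If $i$ is the inclusion of a smooth relative divisor in a smooth scheme over some base, then $i^!\Lambda\cong\Lambda(-1)[-2]$ (XVI, 3.7).

The ring $E$ below is a forcing algebra in the sense of Hochster [1994]. For the relation between forcing algebras, valuations and integral closure, see Brenner [2006].

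**Theorem 2.1.** *Let $R$ be a complete local domain with fraction field $K$. Let $x\in R[T]$ be a linear form whose coefficients generate a nonzero proper ideal $I$, and set $E=R[T]/(x-1)$. Let $B$ be a finitely generated $R$-algebra admitting an $R$-algebra map $B\to E$. If*
$$\dim(K\otimes_RB)\le\operatorname{ht}I-2,$$
*then $\mathfrak nVB\ne VB$ for every DVR $(V,\mathfrak n)$ containing $R$.*

*Proof.* Take $a=0$, and write $h=\operatorname{ht}I$ and $\rho=\dim(K\otimes B)$. Let $i:Z=V(I)\to X$, let $U=X\setminus Z$, and let $f:Y=\operatorname{Spec}B\to X$. Choose a nonempty regular open subset $j:X^0\to X$, contained in $U$, over which the fibers of $f$ have dimension at most $\rho$. Set
$$\mathcal G=f^*j_!\Lambda,\qquad\mathcal F=Rf_*\mathcal G,\qquad\mathcal D=\mathbb D\mathcal F.$$
Since $\delta(\mathcal G)\le\rho$, the affine Lefschetz theorem gives
$$\delta(\mathcal H^q\mathcal F)\le\rho-q.\tag{3}$$
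We construct a class in $H^0(X,\mathcal D)$ that is nonzero at the generic point, and then restrict it to $V$.

*Step 1: a class on $U$.* The map $\pi:\operatorname{Spec}E\to X$ is a bundle of affine spaces over $U$, because $x=1$ can be solved for one variable wherever its coefficient is invertible. Since $\pi$ factors through $f$, we have maps
$$j_!\Lambda\longrightarrow\mathcal F\longrightarrow R\pi_*\pi^*j_!\Lambda,$$
whose composite is an isomorphism on $U$. This gives a retraction $\mathcal F|_U\to j_!\Lambda|_U$. As $\omega_{X^0}=\Lambda$, there is also a map $j_!\Lambda\to\omega_X$ that is an isomorphism on $X^0$. Composing the two, we obtain
$$\gamma\in\operatorname{Hom}(\mathcal F|_U,\omega_U)=H^0(U,\mathcal D),$$
whose germ at the geometric generic point is nonzero.

*Step 2: the class extends to $X$.* The obstruction lies in
$$H^1_Z(X,\mathcal D)=\operatorname{Ext}^1(i_*i^*\mathcal F,\omega_X).$$
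Let $Z_q\subset Z$ be the closure of the support of $i^*\mathcal H^q\mathcal F$. Filtering $i^*\mathcal F$ by its cohomology sheaves, we see that it suffices to prove
$$\operatorname{Ext}^{q+1}\big(\mathcal H^q\mathcal F|_{Z_q},\ \omega_{Z_q}\big)=0\quad\text{for all }q.$$
We have $\delta(Z_q)\le-h$, and $\delta(Z_q)\le\rho-q$ by (3). Adding these inequalities gives
$$-2\delta(Z_q)\ge h-\rho+q\ge q+2 .$$
By (2), the complex $\omega_{Z_q}$ lies in degrees at least $q+2$, so the Ext group vanishes. Thus $\gamma$ extends to $H^0(X,\mathcal D)$.

*Step 3: restriction to $V$.* Suppose that $\mathfrak nVB=VB$, and let $L$ be the fraction field of $V$. A uniformizer of $V$ is then a unit in $VB$, so $VB=L\otimes B$. Hence $V\otimes B\to L\otimes B$ is surjective, and the generic fiber $Y_L$ is closed as well as open in $Y_V$. So $Y_V=Y_L\sqcup Y'$, where $Y'$ lies over the closed point.

By (1) we have $\mathcal D=Rf_!\mathbb D\mathcal G$. By base change, the pullback of $\mathcal D$ to $\operatorname{Spec}V$ is therefore a direct sum $\mathcal D_1\oplus\mathcal D_2$, with summands coming from $Y_L$ and $Y'$. The stalk of $\mathcal D_1$ at the closed point is zero, as is the stalk of $\mathcal D_2$ at the generic point.

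A global section of $\mathcal H^0(\mathcal D_1)$ has closed support that misses the closed point, so it is zero. Thus the pullback of $\gamma$ has zero germ at the generic point of $\operatorname{Spec}V$. That point maps to the generic point of $X$, which contradicts Step 1. ∎

The bound cannot be relaxed to $\operatorname{ht}I-1$. Take $B=E$, let the coefficients of $x$ be a system of parameters, and let $V$ dominate $R$.

## 3. Height Theorems

We can now prove the main result. In its statement, both sides are infinite if $I=R$.

**Theorem 3.1. Nonlinear Height Theorem.** *Let $R$ be a Noetherian ring, let $x\in R[T]$ be a linear form, and let $I$ be the ideal generated by its coefficients. Then*
$$\operatorname{agr}I=\min\ \operatorname{trdeg}_S S[A].$$
*The minimum is over all $R$-subalgebras $A\subset R[T]$ containing $x$, and all homomorphisms from $R$ to a local domain $(S,\mathfrak n)$ with kernel a minimal prime, such that $x^k\in\mathfrak nS[A]$ for some $k\ge1$.*

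*If $R$ is locally equidimensional and universally catenary, this minimum equals $\operatorname{ht}I$.*

*Proof.* Let $A$ and $S$ be as in the statement, and put $\kappa=\operatorname{trdeg}_SS[A]$. Let $Q$ be the kernel of $R\to S$ and $\mathfrak p$ the preimage of $\mathfrak n$. Since $x^k\in\mathfrak nS[T]$, we have $I\subset\mathfrak p$. We will find a minimal prime $z$ of $\widehat{R_{\mathfrak p}}$ with $\operatorname{ht}(I\cdot\widehat{R_{\mathfrak p}}/z)\le\kappa$.

An expression for $x^k$ involves only finitely many elements of $A$, so we may assume $A$ is finitely generated. The minimal primes of $Q\widehat{R_{\mathfrak p}}$ are minimal in $\widehat{R_{\mathfrak p}}$. We may therefore replace $R$ by $(R/Q)_{\mathfrak p}$, and $A$ by the subalgebra that its image generates. We may also assume $I\neq0$. Now $R\subset S$, so $S[A]=SA$ and $\kappa=\dim(K\otimes A)$, where $K$ is the fraction field of $R$.

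By Lemma 1.2 we may take $S$ to be a DVR dominating $R$. Passing to completions gives a map $\widehat R\to\widehat S$. Choose a minimal prime $z$ of $\widehat R$ inside its kernel, and let $R'=\widehat R/z$, with fraction field $K'$. By going down, $R\subset R'$. Apply Lemma 1.2 to the $\widehat R$-module $\widehat R\otimes_RA$. We obtain a DVR $(V,\mathfrak n_V)\supset R'$ with $x^k\in\mathfrak n_VVA$.

Set $B=(R'\otimes_RA)/(x-1)$. This is a finitely generated $R'$-algebra that maps to $R'[T]/(x-1)$. The ring $K'\otimes_RA\subset K'[T]$ is a domain of dimension $\kappa$, so $\dim(K'\otimes B)\le\kappa-1$. The homomorphism $VA\to VB$ sends $x$ to $1$, so $\mathfrak n_VVB=VB$. By Theorem 2.1 we must have $\kappa-1\ge\operatorname{ht}(IR')-1$. Hence $\operatorname{agr}I\le\kappa$.

For the opposite inequality, let $I$ be proper and put $h=\operatorname{agr}I$. Choose $y_i$, $g$, $k$ and $V$ as in Lemma 1.3. The coefficients of $gx^k$ lie in $(y_1,\dots,y_h)$, so
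$$gx^k=y_1a_1+\dots+y_ha_h\qquad\text{with } a_i\in R[T].$$
Let $A=R[x,a_1,\dots,a_h]$. In $V[T]$ we have $x^k=\sum(y_i/g)a_i\in\mathfrak n_VV[A]$. This equation also shows that $x$ is integral over $V[a_1,\dots,a_h]$, so $\operatorname{trdeg}_VV[A]\le h$.

The last assertion follows from the remarks after Definition 1.1. ∎

A module provides natural candidates for $A$. The case $k=1$ of the next theorem contains the Generalized Height Theorem, because $x\in\mathfrak nSN$ implies $x\in\mathfrak nSN^{**}$.

**Theorem 3.2.** *Let $N$ be a finitely generated module over a Noetherian ring $R$, let $x\in N$, and let $R\to(S,\mathfrak n)$ be a homomorphism to a local domain. If $x^k\in\mathfrak nS(\operatorname{Sym}^kN)^{**}$ for some $k\ge1$, then*
$$\operatorname{grade}N^*(x)\le\operatorname{agr}N^*(x)\le\operatorname{rf}_Q(N)$$
*for every minimal prime $Q$ of $R$ that maps to zero in $S$.*

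*Proof.* By Lemma 1.2 we may assume that the kernel of $R\to S$ is $Q$. Let $\xi_1,\dots,\xi_m$ generate $N^*$, and define $f(u)=\sum\xi_i(u)T_i$. The coefficients of $f(x)$ generate $N^*(x)$. Since the module $R[T]_k$ of forms of degree $k$ is free, $\operatorname{Sym}^kf$ extends to a map
$$\phi:(\operatorname{Sym}^kN)^{**}\longrightarrow R[T]_k .$$
Let $A$ be generated by $f(x)$ and the image of $\phi$. Then $f(x)^k\in\mathfrak nS[A]$. By Theorem 3.1, it remains to bound the transcendence degree of $S[A]$.

Write $N_Q=G\oplus N'$, where $G$ is free of rank $\operatorname{rf}_Q(N)$ and $N'$ has no free summand. Then $\operatorname{Sym}^kN_Q=\operatorname{Sym}^kG\oplus N''$, where $N''$ is a quotient of $N'\otimes N_Q^{\otimes(k-1)}$.

Every linear form on $N'$, and hence every linear form on $N''$, takes values in $QR_Q$. The socle of the Artinian ring $R_Q$ therefore annihilates $N''^*$ and $N''^{**}$. It follows that $\phi(N''^{**})\subset QR_Q[T]$. We also have $f(N')\subset QR_Q[T]$. So the image of $A$ in $k(Q)[T]$ lies in the $k(Q)$-subalgebra generated by the images of a basis of $G$. Thus $\operatorname{trdeg}_SS[A]\le\operatorname{rf}_Q(N)$. ∎

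The passage to asymptotic grade is forced. The hypothesis on $R$ in the Generalized Height Theorem is necessary for each individual ring.

**Proposition 3.3.** *Suppose that $R$ is not both locally equidimensional and universally catenary. Then there are a finitely generated module $N$, an element $x\in N$, and a homomorphism from $R$ to a DVR $(V,\mathfrak n_V)$ with kernel a minimal prime $Q$, such that $x\in\mathfrak n_VVN$ and $\operatorname{ht}N^*(x)>\operatorname{rf}_Q(N)$.*

*Proof.* There are a prime $\mathfrak p$ and a minimal prime $z$ of $\widehat{R_{\mathfrak p}}$ such that $h=\dim\widehat{R_{\mathfrak p}}/z<\operatorname{ht}\mathfrak p$. Apply Lemma 1.3 to $I=\mathfrak p$. Let $N$ have generators $e_1,\dots,e_h,x$ and the single relation $\sum y_ie_i+gx=0$.

Since $g\notin Q$, the module $N_Q$ is free of rank $h$. In $VN$ we have $x=-\sum(y_i/g)e_i\in\mathfrak n_VVN$. But $N^*(x)=(y_1,\dots,y_h):g$ contains $\mathfrak p^k$, so its height exceeds $h$. ∎

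**Example 3.4.** Polynomials of higher degree are needed to attain the minimum in Theorem 3.1. Let $R=\Bbbk[t^2,t^3]$ and $x=t^2T_1+t^3T_2$, so that $\operatorname{ht}I=1$.

If $A\ni x$ has transcendence degree one and is generated by linear forms, these forms are multiples $cx$ with $c\in\Bbbk[t]$. Hence $V[A]=V[x]$ for every valuation ring $V\supset R$, and no power of $x$ lies in $\mathfrak n_VV[A]$. On the other hand, $x^2=t^2a$ with
$$a=t^2T_1^2+2t^3T_1T_2+t^4T_2^2\in R[T].$$
So $A=R[x,a]$ attains the minimum, with $S=\Bbbk[t]_{(t)}$.

## 4. Determinantal Ideals

Because Theorem 3.1 asks for only one local domain $S$, it extends formally from the vanishing of a vector to its membership in any subvariety.

Let $R$ be a universally catenary Noetherian domain with fraction field $K$, and identify $K^m$ with the linear forms in $K[T]$. Let $W\subset K^m$ be a subspace, and set $A=\operatorname{Sym}(W)\cap R[T]$. Let $C\subset W$ be an integral closed $K$-subscheme of codimension $c$, and let $\mathfrak a\subset R[Z_1,\dots,Z_m]$ be the ideal of polynomials vanishing on $C$. For $x\in R^m$ write $\mathfrak a(x)=\{p(x)\mid p\in\mathfrak a\}$.

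**Theorem 4.1.** *Let $x\in W\cap R^m$. Suppose there are a local domain $(S,\mathfrak n)\supset R$ with fraction field $L$, and a point $y\in C(L)$, such that $(x-y)^k\in\mathfrak nS[A]$ for some $k\ge1$. Then $\operatorname{ht}\mathfrak a(x)\le c$.*

For $k=1$ and $y=0$, with $C$ a cone, compare Flenner and Ulrich [2005, 3.15]. Cutting out a section by linear equations and counting dimensions is the method of that paper and of Eisenbud, Huneke and Ulrich [2001].

*Proof.* Replace $S$ by a valuation ring of $L$ that dominates it. Since $(x_i-y_i)^k\in\mathfrak n$, we then have $y\in S^m$. So $Z\mapsto y$ defines a homomorphism from the domain $R'=R[Z]/\mathfrak a$ to $S$.

Let $x'=\sum(x_i-Z_i)T_i\in R'[T]$, and let $A'$ be the $R'$-algebra generated by $A$ and $x'$. Since $C\subset W$, we have
$$K\otimes_RA'=K[C]\otimes_K\operatorname{Sym}(W).$$
Hence $L\otimes_{R'}A'\to L[T]$ is injective, and the hypothesis says that $x'^k\in\mathfrak nSA'$. By Lemma 1.2 the same holds for some DVR containing $R'$.

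The transcendence degree of $A'$ over $R'$ is $w=\dim W$. By Theorem 3.1, the ideal $I'=(x_1-Z_1,\dots,x_m-Z_m)$ lies in a prime $\mathfrak P$ of $R'$ with $\operatorname{ht}\mathfrak P\le w$. Now $R'/I'=R/\mathfrak a(x)$. So $\mathfrak p=\mathfrak P\cap R$ contains $\mathfrak a(x)$ and has the same residue field as $\mathfrak P$. The dimension formula gives $\operatorname{ht}\mathfrak P=\operatorname{ht}\mathfrak p+(w-c)$, whence $\operatorname{ht}\mathfrak p\le c$. ∎

For $\varphi:M\to N$, let $I_{t+1}(\varphi)$ be generated by the $(t+1)$-minors of the matrix $(\xi_i(\varphi(u_j)))$, where the $u_j$ generate $M$ and the $\xi_i$ generate $N^*$.

**Corollary 4.2.** *Let $R$ be a universally catenary Noetherian domain. Let $M$ and $N$ be finitely generated of ranks $e$ and $r$, let $\varphi\in H=\operatorname{Hom}_R(M,N)$, and let $0\le t<\min\{e,r\}$. Suppose that for some local domain $(S,\mathfrak n)\supset R$ with fraction field $L$, some $\psi\in L\otimes H$ of rank at most $t$, and some $k\ge1$,*
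$$(\varphi-\psi)^k\in\mathfrak nS(\operatorname{Sym}^kH)^{**}.$$
*Then $\operatorname{ht}I_{t+1}(\varphi)\le(e-t)(r-t)$.*

*Proof.* The matrix entries define a map $H\to R^m$, which identifies $K\otimes H$ with a subspace $W$. The induced map $(\operatorname{Sym}^kH)^{**}\to R[T]$ has image in $A$. The maps of rank at most $t$ form an irreducible subvariety $C\subset W$ of codimension $(e-t)(r-t)$, and the $(t+1)$-minors belong to $\mathfrak a$. Now apply Theorem 4.1. ∎

Take $S=R$ local and $\psi=0$. For such rings, this is the bound of Flenner and Ulrich [2005, 4.2] with their $p$-ampleness weakened to ampleness, in every characteristic. Their hypothesis implies ours with $k$ a power of $p$.

The local theorem has a projective consequence. A vector bundle $\mathcal E$ on a projective variety is *big in the sense of Viehweg* if, for some very ample $\mathcal O(1)$ and some $k\geq1$, the bundle $(\operatorname{Sym}^k\mathcal E)(-1)$ is generated by global sections at the generic point. By a *cone* in a vector bundle over an integral scheme we mean a closed subset of the total space that contains the zero section and is stable under scalars.

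**Corollary 4.3.** *Let $X$ be a projective variety over an algebraically closed field, and let $\mathcal E$ be big in the sense of Viehweg. Let $C\subset\mathcal E$ be an irreducible cone of codimension $c\le\dim X$. Then, for every section $s$, the set $s^{-1}(C)$ is nonempty and has a component of codimension at most $c$.*

For ample bundles this is due to Bloch and Gieseker [1971] and Fulton and Lazarsfeld [1981, 1983]. Buttinelli, Lopez and Vacca [2025, 4.3] obtain nonvanishing results for big bundles that are also nef or globally generated.

*Proof.* Let $R=\bigoplus_{i\ge0}H^0(X,\mathcal O(i))$, and let $K_0$ be the function field of $X$. Then $K=K_0(z)$ for any nonzero $z\in R_1$. Embed $\mathcal E$ as a subbundle of some $\mathcal O(b)^m$. The section $s$ becomes a vector $x\in R^m$. The generic fibers of $\mathcal E$ and $C$ give a subspace $W\subset K^m$ and an irreducible subvariety $C_K\subset W$ of codimension $c$.

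Global sections of $(\operatorname{Sym}^k\mathcal E)(-1)$ give elements of $A$. By bigness, $x^k$ is a linear combination of these with coefficients in $K_0z$. Thus Theorem 4.1 applies with $y=0$ and $S=K_0[z]_{(z)}$. It yields a prime $\mathfrak p\supset\mathfrak a(x)$ of height at most $c<\dim R$.

So $\mathfrak p$ lies in the complement $U$ of the vertex of $\operatorname{Spec}R$. The pullback of $C$ is closed in $\mathbb A^m_U$ and contains $C_K$, so it contains $V(\mathfrak a)|_U$. Therefore the flat map $U\to X$ sends $\mathfrak p$ to a point of $s^{-1}(C)$ of codimension at most $c$. ∎

## 5. Connectedness

For this section we assume more: the module is locally free on the punctured spectrum, and the hypothesis on $x^k$ holds over $R$ itself. Flenner and Ulrich [2005, 3.11 and 3.12] prove the conclusion below, for cones with geometrically irreducible fibers of constant dimension, when $x\in\mathfrak mN$ or under $p$-ampleness.

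**Theorem 5.1.** *Let $(R,\mathfrak m)$ be a complete local domain of dimension $d$ with punctured spectrum $U$. Let $\mathcal E$ be a vector bundle on $U$, and let $C\subset\mathcal E$ be an irreducible cone of codimension $c\le d-2$. Let $x$ be a section such that*
$$x^k\in\mathfrak m\,H^0(U,\operatorname{Sym}^k\mathcal E)\quad\text{for some }k\ge1.$$
*Then $D=x^{-1}(C)$ is nonempty and connected. It remains connected after removing any closed subset of $\operatorname{Spec}R$ of dimension at most $d-c-2$.*

*Proof.* We prove the first assertion in Steps 1–4 and the second in Step 5.

*Step 1: reductions.* Let $R'$ be the quotient of the strict henselization of $R$ by a minimal prime. It is an excellent strictly henselian domain, integral over $R$. Some irreducible component $C'$ of the pullback of $C$ maps onto $C$. This component is a cone of codimension $c$, and $x^{-1}(C')$ maps onto $D$. So we may assume that $R$ is excellent and strictly henselian, instead of complete, and ignore Tate twists.

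Replace $(\mathcal E,C,x)$ by $(\mathcal E\oplus\mathcal O,\ C\times\mathbb A^1,\ (x,0))$. Then the integral scheme $G$ of lines contained in $C$ maps onto $U$. Let $Z\subset G$ be the closed set of lines that contain the value of $x$. Its image in $U$ is $D$, so it suffices to show that $Z$ is nonempty and connected. We may assume that $O=G\setminus Z$ is nonempty.

Extend $G$ to an integral projective scheme $p:\overline G\to X=\operatorname{Spec}R$ with $p^{-1}(U)=G$. Put $r=\operatorname{rank}\mathcal E$ and $n=d+r-c-1$, so that $n>r$. Choose the constant $a$ of Section 2 so that $\delta(\overline G)=0$. The closed point of $X$ then has $\delta=-n$.

*Step 2: duality.* Let $\iota:O_1\to\overline G$ be any open subset contained in $G$. By (1), $\iota_!\omega_{O_1}=\mathbb DR\iota_*\Lambda$. This complex vanishes on the closed fiber of $p$, so it has no cohomology on $\overline G$, by proper base change. Using (1) for $p$, we obtain
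$$H^q(G,\iota_!\omega_{O_1})\cong H^{q+1}_{\mathfrak m}\big(X,\mathbb DR(p\iota)_*\Lambda\big)\cong H^{2n-1-q}(O_1,\Lambda)^\vee.\tag{4}$$
The second isomorphism holds because the dualizing complex of the closed point is $\Lambda[-2n]$. In particular, (2) shows that $H^q(O_1,\Lambda)=0$ for $q\ge2n$.

*Step 3: vanishing.* Let $Y$ be the $U$-scheme of linear forms $\xi$ on $\mathcal E$ with $\xi(x)=1$. The hypothesis gives an equation $1=\sum z_ia_i$ on $Y$, with $z_i\in\mathfrak m$. Each open set $Y_{z_i}$ is affine, so $Y$ is affine.

Let $P=G\times_UY$, and let $\Delta\subset P$ be the locus where $\xi$ vanishes on the line. The complement $P\setminus\Delta$ is affine over $Y$, hence affine. The scheme $P$ is an $\mathbb A^{r-1}$-bundle over the open set $O'\subset G$ where $x\ne0$. The divisor $\Delta$ lies over $O$, and over $O$ the pair $(P,\Delta)$ is locally a product with $(\mathbb A^{r-1},\mathbb A^{r-2})$. The Gysin sequence therefore reads
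$$H^{q+1}(P\setminus\Delta,\Lambda)\longrightarrow H^q(O,\Lambda)\longrightarrow H^{q+2}(O',\Lambda).$$

Let $q\ge2n-2$. The right-hand term vanishes by Step 2. The left-hand term vanishes by the affine Lefschetz theorem, since $\delta(P)\le r-1$ and $q+1>n+r-1$. Thus $H^q(O,\Lambda)=0$. Let $\mathcal D$ be the extension by zero of $\omega_O$ to $G$. By (4),
$$H^0(G,\mathcal D)=H^1(G,\mathcal D)=0.$$

*Step 4: connectedness.* On a dense regular open subset of $O$ we have $\omega_O=\Lambda$. The dualizing complex of the complement lies in degrees at least $2$, by (2). So the section $1$ extends to a class $\gamma\in H^0(O,\mathcal D)$ that is nonzero at the generic point. Since $H^0(G,\mathcal D)=0$, the set $Z$ is nonempty.

Suppose that $Z=Z_1\sqcup Z_2$, with both parts closed and nonempty. Since $H^1(G,\mathcal D)=0$, the Mayer–Vietoris sequence gives $\gamma=\gamma_1-\gamma_2$ with $\gamma_i\in H^0(G\setminus Z_i,\mathcal D)$. The germ of $\gamma_1$ vanishes at the points of $Z_2$, hence on a nonempty open set, hence at the generic point. The same argument applies to $\gamma_2$. This contradicts the choice of $\gamma$.

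*Step 5: removing a closed set.* Return to the original $R$, $\mathcal E$ and $C$. Locally, $D$ is cut out of $C$ by $\operatorname{rank}\mathcal E$ equations. By Krull's theorem and the dimension formula, every component of $\overline D=D\cup\{\mathfrak m\}$ has dimension at least $d-c$.

Let $s=d-c-2$, and suppose that a closed set $\Sigma$ of dimension at most $s$ disconnects $D$. Then $\overline D=D_1\cup D_2$, where the $D_i$ are nonempty unions of components and $D_1\cap D_2\subset\Sigma\cup\{\mathfrak m\}$. Choose $t_1,\dots,t_s\in\mathfrak m$ with $V(t)\cap\Sigma\subset\{\mathfrak m\}$. Each $D_i\cap V(t)$ has dimension at least $2$, so $D\cap V(t)$ is disconnected. This contradicts the first assertion, applied to the section $(x,t)$ of $\mathcal E\oplus\mathcal O^s$ and the cone $C\times0$. ∎

**Corollary 5.2.** *Let $X$ be a normal projective variety over an algebraically closed field, and let $\mathcal E$ be an ample vector bundle on $X$. Let $C\subset\mathcal E$ be an irreducible cone of codimension $c<\dim X$ whose generic fiber is geometrically irreducible. Then $s^{-1}(C)$ is connected for every section $s$.*

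*Proof.* Let $R$ be the completion at the vertex of the section ring of a very ample $\mathcal O(1)$. It is a normal domain of dimension $\dim X+1$. Its punctured spectrum $U$ is flat and surjective over $X$, and the pullback of $C$ to $U$ is irreducible.

Choose $k$ such that $(\operatorname{Sym}^k\mathcal E)(-1)$ is generated by global sections $a_j$, and let the $z_i$ span $H^0(X,\mathcal O(1))$. The products $z_ia_j$ are sections of the $k$th power of the ample tautological bundle on $\mathbb P(\mathcal E)$, and they have no common zero. Hence a power of $s$ lies in the ideal they generate in $\bigoplus_nH^0(X,\operatorname{Sym}^n\mathcal E)$.

On $U$ the $z_i$ become elements of $\mathfrak m$, so Theorem 5.1 applies. The preimage of $s^{-1}(C)$ in $U$ is connected, and therefore so is $s^{-1}(C)$. ∎

**Corollary 5.3.** *Let $X$ be an irreducible projective variety over an algebraically closed field of characteristic different from $2$. Let $\mathcal F$ be a vector bundle of rank $e$, with a quadratic form taking values in a line bundle $\mathcal L$. Suppose that $\operatorname{Sym}^2\mathcal F^*\otimes\mathcal L$ is ample, and let $0\le t<e$. If $\dim X>\binom{e-t+1}2$, then the locus where the form has rank at most $t$ is connected.*

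*Proof.* We may replace $X$ by its normalization. The forms of rank at most $t$ make up a locally trivial cone, with geometrically irreducible fibers of codimension $\binom{e-t+1}2$. Apply Corollary 5.2. ∎

Over $\mathbb C$ this was conjectured by Fulton and Lazarsfeld [1981, Remark 2, p. 50]. Tu [1989] proved it for even $t$, and Harris and Tu [1990] proved it for odd $t$ under a stronger assumption on $\dim X$. See Chaput [2005] for cases of small corank. As far as we know, the general case of odd $t$ is new.
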